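\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,stmaryrd}
\usepackage[margin=.9in]{geometry}
\numberwithin{equation}{section}

\newcommand{\ls}{\lesssim}
\newcommand{\p}{\partial}
\newcommand{\dt}{\partial_t}
\newcommand{\ep}{\varepsilon}
\newcommand{\jg}{\llbracket\gamma\rrbracket}
\newcommand{\sv}{\mathscr{V}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\diverge}{div}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title[Breakdown of contact lines in fluids]{Finite-time breakdown of contact lines in fluids: 2D Stokes flow}
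\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a Stokes fluid in a two-dimensional open-top vessel, subject to gravity, surface tension, Navier slip, and a law relating the speed of each contact point to the dynamic contact angle. Guo and Tice proved that solutions which start close to equilibrium are global. We prove that the model is not globally well-posed without this smallness: singularities form in finite time at the contact points. Whenever the largest speed allowed by the contact law is small compared with the capillary velocity, we construct a solution, unique in its class, whose contact angle reaches $\pi$ in finite time. This covers every equilibrium angle. The free surface remains a graph and stays regular away from the walls. Its terminal profile is universal: at distance $r$ from a contact point it makes the angle $(\sqrt2\,\pi+o(1))/|\log r|$ with the wall, whatever the physical parameters.
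\end{abstract}

\maketitle

\section{Introduction}

\subsection{Formulation in Eulerian coordinates}

A viscous liquid partly fills a planar vessel $\mathcal V$. We take $\mathcal V$ to be bounded, open, simply connected, symmetric under $x_1\mapsto-x_1$, and smooth below its rim, with
\[
\mathcal V\cap\{x_2\ge0\}=(-\ell,\ell)\times[0,L).
\]
At time $t$ the liquid occupies
\[
\Omega(t)=(\mathcal V\cap\{x_2\le0\})\cup\{|x_1|<\ell,\ 0<x_2<\zeta(x_1,t)\},
\]
where $\zeta>0$ and $\zeta(\pm\ell,t)<L$. The graph of $\zeta$ is the free surface $\Sigma(t)$, and the rest of the boundary is the wetted wall $\Sigma_s(t)$. The contact angles $\omega_\pm\in(0,\pi)$, measured through the liquid, and the curvature are given by
\[
\cos\omega_\pm=\pm\frac{\p_1\zeta}{\sqrt{1+|\p_1\zeta|^2}}(\pm\ell,t),\qquad \mathcal H(\zeta)=\p_1\Big(\frac{\p_1\zeta}{\sqrt{1+|\p_1\zeta|^2}}\Big).
\]

Let $u$ be the velocity and $P$ the pressure with its hydrostatic part removed. Put $e(u)=\frac12(\nabla u+\nabla u^T)$ and $\mathbb T=2\mu e(u)-PI$, and let $\nu$ be the outward normal. The system studied in \cite{GT1} is
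\begin{equation}\label{model}
\begin{cases}
\diverge\mathbb T=0,\quad\diverge u=0&\text{in }\Omega(t)\\
\mathbb T\nu=(\sigma\mathcal H(\zeta)-g\zeta)\nu&\text{on }\Sigma(t)\\
\dt\zeta=u_2-u_1\p_1\zeta&\text{on }\Sigma(t)\\
u\cdot\nu=0,\quad(\mathbb T\nu+\beta u)\cdot\nu^\perp=0&\text{on }\Sigma_s(t)\\
\dt\zeta(\pm\ell,t)=\sv(\jg-\sigma\cos\omega_\pm).
\end{cases}
\end{equation}
The viscosity $\mu$, surface tension $\sigma$, gravity $g$, and slip friction $\beta$ are positive. The wall energy jump satisfies $|\jg|<\sigma$. The response function $\sv$ is an increasing $C^2$ diffeomorphism of $\R$ with $\sv(0)=0$.

\begin{dfn}\label{regular}
A solution of \eqref{model} on $[0,T)$ is \emph{regular} if $\zeta\in C^1([-\ell,\ell]\times[0,T))$ and if for each $T'<T$ there is $q>1$ such that $(u,P,\zeta)$ is bounded in $W^{2,q}(\Omega(t))\times W^{1,q}(\Omega(t))\times W^{2,q}(-\ell,\ell)$ for $0\le t\le T'$.
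\end{dfn}

The weighted spaces of \cite{GT1} embed into these spaces, so the solutions studied there are regular.

\subsection{Equilibrium state}\label{sec_eq}

An equilibrium of \eqref{model} is a capillary surface whose angle obeys Young's relation $\cos\omega_{eq}=\jg/\sigma$. Our reference configuration is instead the capillary surface $\Sigma$ with angle $\pi$. It is the convex cap whose curvature, as a function of the inclination $\vartheta\in[-\pi/2,\pi/2]$, is
\[
\kappa=\sqrt{(2g/\sigma)(C_0-\cos\vartheta)},\qquad\text{where $C_0>1$ is fixed by}\quad\int_0^{\pi/2}\frac{\cos\vartheta}{\kappa}\,d\vartheta=\ell.
\]
We place its endpoints on the walls at a height in $(0,L)$. Then $\sigma\kappa=P_0-gx_2$ on $\Sigma$ for a constant $P_0$, and $\kappa>0$ up to the endpoints. Let $\Omega$ be the corresponding fluid domain and $\Sigma_s$ its wetted wall. Since $\Sigma$ is tangent to the walls, $\p\Omega$ is $C^{1,1}$, and it is smooth on each side of the two contact points.

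\subsection{Discussion of the model}

Contact laws of the type used in \eqref{model} go back to Blake--Haynes \cite{BH}. Their combination with Navier slip was advocated by Ren--E \cite{RE}. Guo--Tice \cite{GT1}, together with the local theory of Zheng--Tice \cite{ZT}, proved that small perturbations of an equilibrium exist globally and decay exponentially. The stability theory has since been extended to the 2D Navier--Stokes equations \cite{GT2,GTWYZ}, to sessile drops \cite{TW,Yang}, and, at the level of a priori estimates, to three dimensions \cite{GTY}. Gnann--Kn\"upfer--Lam--Masmoudi--Sauer \cite{GKLMS} proved local well-posedness near a wedge with a small fixed angle. Fricke--K\"ohne--Bothe \cite{FKB} showed that a relaxing angle is incompatible with a velocity that is $C^1$ up to the contact line.

The stability results concern solutions near a state of rest. They leave open whether the model continues to make sense farther away. The natural place to look for trouble is the last equation of \eqref{model}, which never lets a contact point advance faster than
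\[
V_{max}=\sv(\sigma+\jg).
\]
This speed corresponds to the angle $\pi$. In coating experiments, an apparent angle approaching $\pi$ at a maximal speed marks the failure of wetting \cite{BR}.

Flows with angle $\pi$ were studied by formal asymptotics by Benney--Timson \cite{BT} and Benilov--Vynnycky \cite{BV}. Singularities of the reduced equation in \cite{BV} were examined by Pelinovsky--Giniyatullin \cite{PG}. For viscous free boundary problems without contact lines, finite-time self-intersection was proved in \cite{CCFGG,CS,GG}. We know of no earlier proof that a regular solution of a Stokes or Navier--Stokes contact line model becomes singular at the contact line. That is what we prove here, for the system \eqref{model} itself and without external forcing.

\subsection{Reformulation of \eqref{model}}

Except in Section \ref{sec_statements}, we rescale time, velocity, and pressure so that $\sigma=2\mu=1$. All the solutions we construct are symmetric in $x_1$, and we write $\omega=\omega_\pm$.

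Parametrize $\p\Omega$ counterclockwise by arclength as $z_0(s)$, with $\Sigma=\{0<s<s_0\}$. Let $\bt=z_0'$ and let $\bn=\bt^\perp$ be the inward normal, so that $\p_s\bt=\kappa\bn$. For a vector $w$ we write $w_\parallel=w\cdot\bt$ and $w_\perp=w\cdot\bn$. Fix a smooth, symmetric, vertical vector field $b$ that is supported close to the contact points and equals $e_2$ near them. We describe the free surface by
\[
z(s,t)=z_0(s)+h(s,t)\bn(s)+a(t)b(z_0(s)),\qquad h(0,t)=h(s_0,t)=0.
\]
Set $c=\sin^2\omega$, where $\omega$ will be close to $\pi$, and
\begin{equation}\label{vars}
\varphi=\p_sh,\qquad\psi=\frac{(\p_sz)_\perp}{(\p_sz)_\parallel},\qquad S=\frac{\psi}{\sqrt{1+\psi^2}},\qquad N=\sqrt{1-c}-\sqrt{1-S^2}.
\end{equation}
The unit tangent of $\Sigma(t)$ is $S\bn-N\bt+\sqrt{1-c}\,\bt$. Hence, for the pressure $p=P-P_0$, the traction on the free surface per unit of $s$ is
\begin{equation}\label{traction}
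\p_s(S\bn-N\bt)+k_\Sigma,\qquad k_\Sigma=\sqrt{1-c}\,\kappa\bn-(P_0-g\,z\cdot e_2)(\p_sz)^\perp.
\end{equation}
The kinematic condition and the contact law become
\begin{equation}\label{kinematic}
\dt h=u_\perp-\psi U-Vb_\perp,\qquad U=(u-Vb)_\parallel,\qquad\dot a=V=\sv(\jg+\sqrt{1-c}).
\end{equation}
The part of \eqref{traction} that is linear in $h$ is $\p_s(\varphi\bn)+k^{lin}(h)=(\mathcal Lh)\bn$, where
\[
k^{lin}(h)=\kappa\varphi\,\bt+(\kappa^2+g\,\bn\cdot e_2)h\,\bn,\qquad\mathcal Lh=\p_s^2h+(\kappa^2+g\,\bn\cdot e_2)h.
\]

\section{Main results and discussion}

\subsection{Main results}\label{sec_statements}

We first record that the initial surface determines the solution. No smallness or symmetry of the solution is needed.

\begin{thm}\label{main_unique}
Two regular solutions of \eqref{model} with the same initial surface agree as long as both exist.
\end{thm}
\begin{proof}
See Appendix \ref{app_unique}.
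\end{proof}

Our main theorem is the following.

\begin{thm}\label{main}
Fix the vessel, the ratios $g/\sigma$ and $\beta/\mu$, and a number $\Lambda>0$. There are $\ep_0,\alpha,C>0$ with the following property. Suppose that $0<\ep\le\ep_0$ and
\begin{equation}\label{slow}
\frac{2\mu V_{max}}{\sigma}\le\ep^2,\qquad2\mu\sup_{[-2\sigma,2\sigma]}\sv'\le\Lambda.
\end{equation}
Then there are $T\in(0,\infty)$ and a regular solution of \eqref{model} on $[0,T)$ for which the following hold.
\begin{enumerate}
\item The curves $\Sigma(t)$ stay within $C\ep$ of $\Sigma$ in $C^1$. Away from the contact points they are bounded in $H^{5/2}$ and converge in $C^1$ as $t\uparrow T$. The limit $\Sigma(T)$ is a graph that meets the walls only at its endpoints.
\item The contact angle reaches $\pi$ at time $T$:
\[
0<\pi-\omega(t)\le C\ep\Big(\frac{\sigma(T-t)}{2\mu}\Big)^{\alpha/2}\qquad\text{for }0\le t<T.
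\]
In particular $|\p_1\zeta(\pm\ell,t)|\to\infty$, and no regular solution with this initial surface exists beyond $T$.
\item Let $r$ denote the distance to a contact point of $\Sigma(T)$. As $r\to0$, the angle between the tangent of $\Sigma(T)$ and the wall is
\[
\frac{\sqrt2\,\pi+o(1)}{|\log r|},
\]
and the limiting velocity satisfies
\[
u(x,T)=\Big(V_{max}+\frac{\sigma}{2\mu}\,\frac{\pi}{|\log r|}\Big)e_2+o\Big(\frac1{|\log r|}\Big).
\]
\end{enumerate}
\end{thm}
\begin{proof}
The proof is completed in Section \ref{sec_proof}.
\end{proof}

By the third item, neither the tangent of $\Sigma(T)$ nor $u(\cdot,T)$ is H\"older continuous, or even Dini continuous, at the contact points. Condition \eqref{slow} holds in two different regimes.

\begin{cor}
The following hold.
\begin{enumerate}
\item Fix any $\sigma$, $g$, $\sv$, any equilibrium angle in $(0,\pi)$, and any slip length $\mu/\beta$. Then \eqref{model} has solutions that become singular in finite time for all sufficiently small $\mu$.
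\item Fix any $\mu,\sigma,g,\beta,\sv$. If $\omega_{eq}$ is close to $\pi$, then there is a solution that becomes singular in finite time and whose initial curve is within $C(\pi-\omega_{eq})$ in $C^1$ of the equilibrium with the same mass.
\end{enumerate}
\end{cor}
\begin{proof}
The first item is immediate. For the second, $\sigma+\jg\le\sigma(\pi-\omega_{eq})^2/2$, so \eqref{slow} holds with $\ep=C(\pi-\omega_{eq})$. The equilibrium is given by the formulas of Section \ref{sec_eq} with $\pi/2$ replaced by $\omega_{eq}-\pi/2$. It is therefore within $C\ep$ of a vertical translate of $\Sigma$, and matching the mass shows that the translation is $O(\ep)$.
\end{proof}

Thus the smallness hypothesis of \cite{GT1} cannot be dropped, and the basin of attraction of the equilibrium shrinks as $\omega_{eq}\to\pi$.

\begin{remark}
The initial surface is produced by releasing a smooth surface from rest. It has the regularity of Definition \ref{regular}, and we do not claim that it is $C^\infty$ up to the contact points. We do not decide whether singularities occur when $\mu V_{max}/\sigma$ is large, and we do not construct a continuation past $T$.
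\end{remark}

\subsection{Sketch of proof and summary of methods}

\textbf{The slow system:} At a corner of angle $\omega$ the velocity contains a mode $r^{\pi/\omega-1}$. The exponent tends to zero as $\omega\to\pi$, so the range of weights available in \cite{GT1} closes up. The flow then varies slowly in $\tau\approx\log r$, and the nonlinearity accumulates over many scales however small the data are. Let $y(\tau)$ be the local angle between the surface and the wall, and let $v(\tau)$ be the tangential velocity relative to the contact point. We show that at each time, up to smaller terms,
\begin{equation}\label{toy}
\frac{dy}{d\tau}=\frac{yv}{\pi},\qquad\frac{dv}{d\tau}=\frac{y^2-c}{2\pi}.
\end{equation}
The first equation is Cox's viscous bending law \cite{Cox} near the angle $\pi$. The second describes the slip driven by the unbalanced part of the capillary force. Treating $\log r$ as a dynamical variable is familiar from traveling waves of the thin-film equation; see for instance \cite{GW}.

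\textbf{The obstruction:} A regular solution must approach the saddle $(\sqrt c,0)$ as $\tau\to-\infty$. Along such an orbit of \eqref{toy} with $v>0$,
\[
v^2=\tfrac12(y^2-c)-c\log(y/\sqrt c)<\tfrac12y^2.
\]
So a corner can absorb a relative velocity of at most $y/\sqrt2$. On the other hand, the values of $y$ and $v$ at large scales are set by a linear evolution that is unaffected by this restriction. We arrange for that evolution to violate it. The parameter $c$ must then reach zero, and at that moment the solution follows the orbit $y=\sqrt2\,v\sim\sqrt2\,\pi/|\tau|$.

\textbf{Regularity in time:} To justify \eqref{toy} we need $|\dt h|\ls\ep r^\alpha$, with $\alpha$ independent of $c$. This follows from H\"older continuity in time of the nonlinearity. The difficulty is that a change of $c$ acts like a point force, whose velocity field grows logarithmically. We use the contact law, through a comparison argument for differences of solutions of \eqref{toy}, to show that the increments of $c$ gain exactly the missing logarithm. The estimates then close uniformly up to the singular time.

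\subsection{Plan of paper}

Section \ref{sec_ell} treats the Stokes problem in $\Omega$, and Section \ref{sec_lin} the linear evolution and the choice of data. Section \ref{sec_approx} introduces an approximate problem, for which Section \ref{sec_apriori} proves uniform estimates. Section \ref{sec_proof} passes to the limit. Appendix \ref{app_unique} proves uniqueness.

\subsection{Notation and terminology}

\textbf{Constants:} Constants in $\ls$ and $O(\cdot)$ may depend on $\Omega,g,\beta,\Lambda$ and on the objects fixed in Proposition \ref{data}. They never depend on $\ep$, on time, or on the parameter $R$ introduced later. The exponent $\alpha\in(0,1/40)$ is fixed in Proposition \ref{sectorial}. We always take $\ep$ small, and $\iota$ denotes a small constant chosen before $\ep$.

\textbf{The logarithmic coordinate:} Let $s_1$ be the length of $\p\Omega$. On $\Sigma$ we put
\[
\tau=\log\frac{\sin(\pi s/s_1)}{\sin(\pi(s_0-s)/s_1)}\in\R,\qquad r=e^{-|\tau|},\qquad\rho=\frac{ds}{d\tau}.
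\]
Both $r$ and $\rho$ are comparable to the distance to the contact points. Off $\Sigma$, $r$ denotes that distance. By symmetry $h,u_\perp,N$ are even in $\tau$ and $\varphi,S,U$ are odd, so we mostly discuss $\tau\le0$.

Let $H$ be the periodic Hilbert transform on $\p\Omega$. The map $s\mapsto e^\tau$ is a M\"obius transformation taking $\Sigma$ to a half-line, and the quadratic form of $\p_sH$ is M\"obius invariant. The Mellin symbol of the Hilbert transform on a half-line therefore gives
\begin{equation}\label{mellin}
\rho\,\p_sH(f1_\Sigma)=m(D)f\ \text{ on }\Sigma,\qquad m(\xi)=\xi\coth(\pi\xi),\quad D=-i\p_\tau.
\end{equation}
Note that $m(0)=1/\pi$, that $m$ is analytic for $|\im\xi|<1$, and that $1/m$ is analytic for $|\im\xi|<1/2$.

\textbf{Local norms:} Our norms are functions of $\tau$. For $f$ on $\Sigma$ let
\[
|f|_j=\|f\|_{H^{j+1/2}(\tau-1,\tau+1)},\qquad[f]_j=\inf_{\lambda}|f-\lambda|_j,\qquad\|f\|_*=\sup_\tau r^{1/4}|f|_0,
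\]
where the infimum is over constants. For $|\tau|\le1$ we set $[f]_j=|f|_j$ instead. Then $|f|_j(\tau)$ is controlled by $[f]_j(\tau)$ plus the sum of $[f]_0$ over unit steps from $0$ to $\tau$.

Let $\Omega_\tau$ be the part of $\Omega$ where $r$ is comparable to $e^{-|\tau|}$, taken wide enough to border the arc $(\tau-1,\tau+1)$. These sets cover $\Omega$. Put
\[
\|F\|_j=\sum_{i\le j}\|r^i\nabla^iF\|_{L^2(\Omega_\tau)},\qquad\br{u,p}_j=\|\nabla u\|_j+\|p\|_j+1_{|\tau|\le1}\|u\|_0.
\]

\textbf{Weights:} A \emph{weight of rate $\lambda$} is a positive even function with $W(\tau)\le e^{\lambda|\tau-\tau'|}W(\tau')$. The \emph{envelope}
\[
f^*(\tau)=\sup_{\tau'}e^{-2\alpha|\tau-\tau'|}|f(\tau')|
\]
of a bounded function with $|f|$ even is the least weight of rate $2\alpha$ above $|f|$. If $W$ has rate $2\alpha$, then
\begin{equation}\label{envelope}
|f'|\le\alpha f^*+W\quad\Longrightarrow\quad f^*\ls|f|+W.
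\end{equation}
Indeed, $|f(\tau')|\le|f(\tau)|+(2\alpha)^{-1}e^{2\alpha|\tau-\tau'|}(\alpha f^*+W)(\tau)$.

\textbf{Time differences:} For $0<\theta\le1$ we write $\delta f(t)=\delta_\theta f(t)=f(t)-f(t-\theta)$ and
\[
Z_\theta=\theta^\alpha(\theta/r)^{\alpha/8},\qquad W_\theta=\theta^\alpha+Z_\theta.
\]

\section{Elliptic theory for the Stokes problem}\label{sec_ell}

Given symmetric data $(F,G,Q,k)$, we seek $(u,p)$ with $u_\perp=0$ on $\Sigma_s$, $\diverge u=G$, and
\begin{equation}\label{stokes}
\int_\Omega(e(u)-pI):\nabla w+\beta\int_{\Sigma_s}u\cdot w=\int_\Omega F:\nabla w-\int_\Sigma Q\cdot\p_sw+\int_{\p\Omega}k\cdot w
\end{equation}
for all Lipschitz $w$ tangent to $\Sigma_s$. On $\Sigma_s$ the datum $k$ always vanishes in a fixed neighborhood of the contact points, and its $H^{1/2}(\Sigma_s)$ norm is included in $\|k\|_*$.

\subsection{Weighted estimates}

\begin{prop}\label{weighted}
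Let $j\in\{0,1\}$ and let $W$ be a weight of rate $1/4$. If
\[
\|F\|_j+\|G\|_j+[Q_\perp]_j+|Q_\parallel|_j+r^{1/4}\|k\|_*\le W,
\]
then \eqref{stokes} has a solution with
\[
\br{u,p}_j+|u_\perp|_j+[u_\parallel]_j\ls W.
\]
The solution operator is linear, is independent of $W$ and $j$, and agrees with the variational one on data of finite energy.
\end{prop}
\begin{proof}
Korn's inequality and the surjectivity of the divergence give unique solvability in $H^1\times L^2$.

We use the following consequence of Kondrat'ev's theory \cite{KMR,OS}. Suppose that $(w,q)\in H^1\times L^2$ solves the homogeneous problem for $r<r_0$. Then
\begin{equation}\label{decay}
\|\nabla w\|_0+\|q\|_0\ls(r/r_0)^{1/3}\big(\|w\|_{H^1(\Omega)}+\|q\|_{L^2(\Omega)}\big)\qquad\text{for }r<r_0.
\end{equation}
Here the model problem is a half-plane with perfect slip on one half-line and zero traction on the other. This is the symmetric crack problem, whose exponents lie in $\frac12\mathbb Z$. Its only finite-energy mode of exponent $0$ is translation along the wall, so any power below $1/2$ is allowed in \eqref{decay}.

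Integrate by parts in the term containing $Q_\perp\bn$, and split the data by a partition of unity subordinate to the sets $\Omega_n$, $n=0,-1,-2,\dots$. Since $w_\perp=0$ on the wall, Poincar\'e's inequality gives $|w_\perp|_0\ls\|\nabla w\|_0+r|w|_0$. Also $|w|_0\ls(1+|\tau|)\|w\|_{H^1(\Omega)}$. Hence the $n$th piece of the right side of \eqref{stokes} is bounded by
\begin{equation}\label{piece}
CW(n)\big(\|\nabla w\|_{L^2(\Omega_n)}+e^{-|n|/3}\|w\|_{H^1(\Omega)}\big).
\end{equation}
Let $(u^n,p^n)$ be the variational solution for this piece. We claim that
\[
\br{u^n,p^n}_0(\tau)\ls e^{-|\tau-n|/3}W(n)\qquad\text{for }\tau\le0.
\]
For $\tau\le n$ this is \eqref{decay}. For $\tau>n$, pair $(u^n,p^n)$ with the variational solution $(w,q)$ for arbitrary $L^2$ data of unit size supported in $\Omega_\tau$. The problem is symmetric, so the pairing is bounded by \eqref{piece} plus $W(n)\|q\|_{L^2(\Omega_n)}$. Now apply \eqref{decay} to $(w,q)$.

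Summing over $n$ proves the case $j=0$. The case $j=1$ follows from local elliptic regularity on the rescaled sets $\Omega_\tau$, and the boundary bounds follow from the trace theorem.
\end{proof}

\subsection{The principal part}

\begin{prop}\label{principal}
If $F=G=0$, then
\[
|\p_\tau u_\parallel+m(D)Q_\parallel|_0+|m(D)u_\perp-\p_\tau Q_\perp|_0\ls r^{1/4}M,\qquad M=\|Q\|_*+\|k\|_*.
\]
\end{prop}
\begin{proof}
Let $\Pi$ be the stress potential in $\Omega$, whose derivative along an oriented curve is the traction with respect to the right-hand normal. Proposition \ref{weighted} with $W=CMr^{-1/4}$ bounds $u$ and a suitably normalized $\Pi$ by $CM$ in $L^2(\p\Omega)$.

Green's formula for the Stokes system \cite{Poz} expresses $u/2$ on $\p\Omega$ as the single layer potential of $\p_s\Pi$ plus the double layer potential of $u$. The logarithmic part of the Stokeslet is $-(2\pi)^{-1}\log|x|\,I$. After integrating the single layer by parts we obtain $u=-H\Pi+\mathcal K(u,\Pi)$. Near the diagonal, the kernels of $\mathcal K$ are $s'$-derivatives of smooth functions of $(z_0(s)-z_0(s'))/(s-s')$. Since $\p\Omega$ is $C^{1,1}$ and piecewise smooth, they satisfy
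\[
|\p_s^i\mathcal K(s,s')|\ls(r(s)+|s-s'|)^{-i},\qquad i\ge0.
\]
The commutators of $H$ with $\bt$ and $\bn$ have kernels of the same kind. By the Cauchy--Schwarz inequality,
\[
u_\parallel=-H\Pi_\parallel+K_1,\qquad u_\perp=-H\Pi_\perp+K_2,\qquad|(r\p_s)^iK_{1,2}|\ls Mr^{1/2}\quad(i\ge1).
\]

Put $\tilde\Pi=\Pi-Q1_\Sigma$. By \eqref{stokes}, $\p_s\tilde\Pi=k$ on $\Sigma$. Testing with tangential fields shows that
\[
\p_s\tilde\Pi_\parallel=k_\parallel-\beta1_{\Sigma_s}u_\parallel+\kappa\tilde\Pi_\perp
\]
on all of $\p\Omega$, with no point masses. On $\Sigma$ we therefore have
\[
\p_su_\parallel+\p_sH(Q_\parallel1_\Sigma)=-H\p_s\tilde\Pi_\parallel+\p_sK_1,\qquad\p_sHu_\perp-\p_sQ_\perp=\p_s\tilde\Pi_\perp+H\p_sK_2.
\]
The derivatives on the right are $O(M)$ in $L^{4/3}$, and on $\Sigma$ they are $O(Mr^{-1/2})$ in $|\cdot|_0$. The operator $H$ is bounded on $L^{4/3}$ and is pseudolocal, so the right sides are $O(Mr^{-3/4})$ in $|\cdot|_0$. Multiply by $\rho$ and use \eqref{mellin}, recalling that $u_\perp$ vanishes on $\Sigma_s$.
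\end{proof}

\section{The linear evolution}\label{sec_lin}

Let $\hat u[h]$ be the velocity for the data $(0,0,\p_sh\,\bn,k^{lin}(h))$, and define
\[
Ah=\hat u[h]_\perp,\qquad\U(h)=\lim_{\tau\to-\infty}\hat u[h]_\parallel.
\]
Propositions \ref{weighted} and \ref{principal} show that the limit exists, that $|\U(h)|\ls\|\p_sh\|_*$, and that
\begin{equation}\label{A_principal}
|\hat u[h]_\parallel-\U(h)|_1+|Ah-m(D)^{-1}\p_\tau\p_sh|_1\ls r^{1/4}\|\p_sh\|_*\qquad(\tau\le0).
\end{equation}
For a weight $W$, let $X_W$ be the space of even $f$ with finite norm $\sup|f|_1/W$. Let $D_W$ be the space of even $h$ that vanish at the endpoints and have finite norm $\sup[\p_sh]_1/W$.

\subsection{Semigroup estimates}

\begin{prop}\label{sectorial}
There is $\alpha\in(0,1/40)$ such that $A:D_W\subset X_W\to X_W$ is sectorial for every weight $W$ of rate $2\alpha$, and its graph norm is equivalent to the norm of $D_W$. The constants do not depend on $W$, and the resolvents for different weights agree.
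\end{prop}
\begin{proof}
Consider first the principal part, that is, the equation
\begin{equation}\label{resolvent}
m(D)(\lambda h-f)=\p_\tau\varphi,\qquad\varphi=\rho^{-1}\p_\tau h,\qquad|\arg\lambda|\le3\pi/4,\quad|\lambda|\ge1.
\end{equation}
On $H^1_0(\Sigma)$ the associated form satisfies
\[
\Big|\lambda\int_\R\bar h\,m(D)h+\int_\R\rho^{-1}|\p_\tau h|^2\Big|\gtrsim|\lambda|\|h\|^2_{H^{1/2}(\R)}+\int_\R\rho^{-1}(|\p_\tau h|^2+|h|^2)
\]
by Hardy's inequality. We use the Combes--Thomas conjugation argument. Conjugation by $e^{\gamma\tau}$ changes the form by at most $C|\gamma|$ times the right side. If $\alpha$ is small, the Lax--Milgram lemma therefore gives
\[
\|e^{\gamma\tau}\lambda h\|_{H^{1/2}(\R)}\ls\|e^{\gamma\tau}f\|_{H^{1/2}(\R)}\qquad\text{for }|\gamma|\le3\alpha.
\]
For compactly supported $f$ the solution is independent of $\gamma$, by analyticity in $\gamma$. Decomposing $f$ into unit pieces, we find that $|f|_0\le W$ implies $|\lambda h|_0+[\varphi]_0\ls W$. This solution lies in $H^1_0(\Sigma)$, where it is unique.

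If $|f|_1\le W$, then \eqref{resolvent} gives $[\varphi]_1\le C_\lambda W$, so $\p_\tau h\in H_0^1(\Sigma)$. Moreover $\p_\tau h$ solves \eqref{resolvent} with $f$ replaced by $\p_\tau f-m(D)^{-1}\p_\tau(\varphi\,\p_\tau\log\rho)$. Since $\p_\tau^2\log\rho=O(r)$, this function is $O(W)$ in $|\cdot|_0$. The previous bound now yields $|\lambda h|_1+[\varphi]_1\ls W$.

Finally, treating large and bounded $|\tau|$ separately gives
\[
\|\p_sh\|_*\le W(0)\big(\iota\|h\|_{D_W}+C_\iota\|h\|_{X_W}\big)
\]
for each $\iota>0$. By \eqref{A_principal}, $A$ is thus a perturbation of the principal part with relative bound zero.
\end{proof}

The next lemma adapts the classical proof of H\"older maximal regularity \cite[Section 4.3]{Lun} to weights that depend on the time increment.

\begin{lem}\label{holder}
Suppose that $f(t)=0$ for $t\le t_0$ and that $|\delta_\theta f(t)|_1\le KW_\theta$ for $0<\theta\le1$ and $t\le T$, where $T\le t_0+1$. Then the solution of $\dt h=Ah+f$ that vanishes for $t\le t_0$ satisfies
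\[
|\dt h|_1\ls Kr^\alpha,\qquad[\delta_\theta\p_sh]_1\ls KW_\theta\qquad\text{for }t\le T.
\]
\end{lem}
\begin{proof}
Take $K=1$. Multiplying $h$ and $f$ by an exponential in time shifts $A$, so we may assume that $\|A^ne^{\varsigma A}\|\ls\varsigma^{-n}e^{-\varsigma}$ on all the spaces $X_W$. The hypothesis extends to increments $\varsigma>1$, and
\begin{equation}\label{duhamel}
\dt h(t)=-\int_0^\infty h_\varsigma\,d\varsigma,\qquad h_\varsigma=Ae^{\varsigma A}\delta_\varsigma f(t).
\end{equation}
We have $|h_\varsigma|_1\ls\varsigma^{-1}e^{-\varsigma}W_\varsigma$ and $[\p_sh_\varsigma]_1\ls\varsigma^{-2}e^{-\varsigma}W_\varsigma$. By the first bound, the range $\varsigma\le r$ contributes $O(r^\alpha)$.

For $r<\varsigma\le1$, the first bound gives $|\p_sh_\varsigma|_0\ls\varsigma^{\alpha-2}$ at the scale $\varsigma$. Summing the second bound over smaller scales gives $|\p_sh_\varsigma|_1\ls\varsigma^{-2}Z_\varsigma$ at all of them. As $h_\varsigma$ vanishes at the endpoints, $|h_\varsigma|_1\ls r\varsigma^{-2}Z_\varsigma$, which also integrates to $O(r^\alpha)$. The range $\varsigma>1$ contributes $O(r^{1-\alpha/8})$. This proves the first estimate.

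Next apply $\delta_\theta$ to \eqref{duhamel} and rearrange:
\begin{multline*}
\delta_\theta\dt h=-\int_0^\theta Ae^{\varsigma A}\delta_\varsigma\delta_\theta f\,d\varsigma+e^{\theta A}\delta_\theta f-\int_\theta^{2\theta}Ae^{\varsigma A}\delta_\varsigma f\,d\varsigma\\
+\int_{2\theta}^\infty\big(Ae^{(\varsigma-\theta)A}-Ae^{\varsigma A}\big)\delta_\varsigma f\,d\varsigma.
\end{multline*}
In $|\cdot|_1$ this is at most a constant times
\[
W_\theta+\int_0^{2\theta}\varsigma^{-1}W_\varsigma\,d\varsigma+\theta\int_{2\theta}^\infty\varsigma^{-2}W_\varsigma\,d\varsigma\ls W_\theta.
\]
Since $A\delta_\theta h=\delta_\theta\dt h-\delta_\theta f$, the second estimate follows.
\end{proof}

\subsection{Choice of the data}

In a half-plane, normal tractions produce no tangential velocity on the boundary. The following lemma shows that the curvature of $\Sigma$ destroys this decoupling.

\begin{lem}\label{nonzero}
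There is an even $h\in C_c^\infty(\Sigma)$ with $\U(h)\ne0$.
\end{lem}
\begin{proof}
Let $(w,q)$ solve \eqref{stokes} with data $(0,0,\bt,-\kappa\bn)$. These data represent upward unit forces at the two contact points and zero traction on $\Sigma$. Propositions \ref{weighted} and \ref{principal} give $\br{w,q}_1\ls1$ and
\[
w_\parallel=-\pi^{-1}\log s+O(1),\qquad w_\perp=O(s^{1/4})\qquad\text{as }s\to0.
\]
Testing the equations of $w$ and $\hat u[h]$ against each other yields $2\U(h)=\int_\Sigma w_\perp\mathcal Lh\,ds$. Suppose that the lemma fails. Then $\mathcal Lw_\perp=0$, so $w_\perp$ is smooth up to the endpoints and $w_\perp=O(s)$.

Use a complex coordinate $z$ centered at $z_0(0)$, with real axis along $\bt(0)$. The wall is then the negative real axis, and $\Sigma$ is the curve $z=s+i\kappa(0)s^2/2+O(s^3)$. Normalize the stress potential $\Pi$ of $w$ to vanish on $\Sigma$. Goursat's representation \cite{Mus} provides holomorphic functions $f_1,f_2$ with
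\[
w=f_1-z\overline{f_1'}-\overline{f_2},\qquad i\Pi=f_1+z\overline{f_1'}+\overline{f_2}.
\]
Local elliptic regularity gives $|f_1'|\ls1/|z|$. The holomorphic function
\[
E=f_1+zf_1'+f_2=-\im\Pi+i\im w+2i(\im z)f_1'
\]
grows at most logarithmically and is real on the wall. On $\Sigma$ it satisfies
\[
E=-\frac{i\kappa(0)}{\pi}\,s\log s+O(s).
\]

Let $B_0$ be a small disc centered at $0$. For real $\lambda<1$ put
\[
J(\lambda)=\im\int_{\Sigma\cap B_0}E(z)(-z)^{-\lambda-1}dz,
\]
using the branch that is positive on the wall. For $\lambda<0$, apply Cauchy's theorem in $\Omega\cap B_0$. The wall contributes nothing to the imaginary part, so $J$ equals an integral over $\Omega\cap\p B_0$. That integral is real analytic on all of $\R$, and $J$ is real analytic for $\lambda<1$. Hence $J$ stays bounded as $\lambda\uparrow1$. But on $\Sigma$ we have $(-z)^{-\lambda-1}dz=s^{-\lambda-1}(1+O(1-\lambda)+O(s))\,ds$, so
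\[
J(\lambda)=\frac{\kappa(0)}{\pi(1-\lambda)^2}+O\Big(\frac1{1-\lambda}\Big).
\]
This is a contradiction, because $\kappa(0)>0$.
\end{proof}

\begin{prop}\label{data}
There exist times $-\frac12\le t_0<0<t_1\le\frac12$, a smooth nonincreasing function $\Theta$ with $\Theta=1$ for $t\le t_0$ and $\Theta=0$ for $t\ge0$, and an even $h_0\in C^\infty(\bar\Sigma)$ equal to $10s$ near $s=0$, such that the following holds. The solution of
\[
\dt\hat h=A(\hat h-\Theta h_0),\qquad\hat h=h_0\ \text{ for }t\le t_0,
\]
is bounded in $D_{r^\alpha}$ for $t\le t_1$. The functions $\hat y(t)=\p_s\hat h(0,t)$ and $\hat v(t)=\U(\hat h-\Theta h_0)$ satisfy
\[
\hat y\ge1\text{ and }\hat v\ge0\ \text{ for }t\le t_1,\qquad\hat v\le\hat y/4\ \text{ for }t\le0,\qquad\hat v(t_1)=\hat y(t_1).
\]
\end{prop}
\begin{proof}
If $h$ is smooth and vanishes at the endpoints, then $Ah\in X_{r^{1/4}}$. This space lies in the closure of $D_{r^\alpha}$ in $X_{r^\alpha}$, so $t\mapsto e^{tA}h$ is continuous in $D_{r^\alpha}$ up to $t=0$. By Lemma \ref{nonzero} there are an even $h^1\in C_c^\infty(\Sigma)$ and $t_2\in(0,\frac12]$ such that
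\[
\tfrac54\le\U(e^{tA}h^1)\le\tfrac74,\qquad|\p_se^{tA}h^1(0)|\le\tfrac14\qquad\text{for }0\le t\le2t_2.
\]

Let $h^2$ be the even function obtained by cutting off $10s$ at a small scale $d$. Its norm in $D_{r^{-\alpha}}$ is $O(d^\alpha)$. Hence $\U(e^{tA}h^2)=O(d^\alpha)$ for $t\le2t_2$. For $t_2\le t\le2t_2$, the function $Ae^{tA}h^2$ is $O(d^\alpha)$ in $D_{r^{-\alpha}}\subset X_{r^\alpha}$. By \eqref{A_principal}, $e^{tA}h^2$ is then $O(d^\alpha)$ in $D_{r^\alpha}$.

Fix $d$ small and put $h_0=h^1+h^2$. Then $1\le\U(e^{tA}h_0)\le2$ on $[0,2t_2]$. The slope $\p_se^{tA}h_0(0)$ equals $10$ at $t=0$ and is less than $1$ on $[t_2,2t_2]$. Choose $|t_0|\le t_2$ so small that this slope is at least $8$ on $[0,|t_0|]$, and take any $\Theta$ as in the statement. We have
\[
\hat h(t)-\Theta(t)h_0=\int_{-\infty}^t|\Theta'(t')|\,e^{(t-t')A}h_0\,dt'.
\]
Thus $\hat y\ge8$ and $0\le\hat v\le2$ for $t\le0$, while $1\le\hat v\le2$ on $[0,t_2]$ and $\hat y(t_2)<1$. Let $t_1$ be the first time at which $\hat y=\hat v$.
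\end{proof}

\section{The approximate problem}\label{sec_approx}

\subsection{Formulation}

Using a dyadic partition of unity, extend $h\bn$ linearly to a symmetric vector field $\bar h$ on $\Omega$ that vanishes on $\Sigma_s$. Put $\Phi(x)=x+\bar h(x)+ab(x)$. For $j\in\{0,1\}$ and any weight $W$ of rate $1/4$,
\begin{equation}\label{extension}
|\varphi|_j+r|a|\le W\quad\Longrightarrow\quad\nabla\Phi-I=O(W)\text{ in }H^{j+1}\text{ of $\Omega_\tau$ rescaled to unit size}.
\end{equation}
When $\sup|\varphi|_1+|a|$ is small, $\Phi$ is a bi-Lipschitz map of $\Omega$ onto the domain bounded by the wall and the curve $z$. We keep the names $u,p$ for the fields composed with $\Phi$. The Stokes system then takes the form \eqref{stokes}, where $F$ and $G$ are linear in $(\nabla u,p)$, with coefficients that are smooth functions of $\nabla\Phi$ vanishing at $I$.

Let $R\ge\ep^{-2}$. Let $\chi(\tau)$ be an even cutoff with bounded derivatives that equals $1$ for $|\tau|\le R+\ep^{-1/2}$ and vanishes for $|\tau|\ge R+\ep^{-1/2}+1$. Fix a smooth even probability density $\varrho$ supported in $(-1,1)$, and define the \emph{slow variables}
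\[
y=\varrho*S,\qquad v=\varrho*U,
\]
where the convolution is in $\tau$. We now treat $c(t)$ as an independent unknown, and we keep the definitions \eqref{vars} and $U=(u-Vb)_\parallel$. The approximate problem is
\begin{equation}\label{approx}
\begin{cases}
(u,p)\text{ solves \eqref{stokes} with the above $F,G$ and }Q=S\bn-\chi N\bt\\
k=k_\Sigma-\Theta k_0\text{ on }\Sigma,\qquad k=-\beta a(\p_sb)_\parallel u\text{ on }\Sigma_s\\
\dt h=u_\perp-\chi\psi U-Vb_\perp\\
\dot a=V=(1-\Theta)\,\sv(\jg+\sqrt{1-c})\\
v(-R,t)=0.
\end{cases}
\end{equation}
Here $k_0$ is the value of $\p_sQ+k_\Sigma$ at the state $h=\ep h_0$, $a=0$, $c=S^2|_{s=0}$. At this state $N=O(\ep^2r)$, so
\[
|k_0-\ep(\mathcal Lh_0)\bn|_0\ls\ep^2
\]
uniformly in $R$. This state, with $u=p=0$, solves \eqref{approx} for $t\le t_0$, and we start from it. The term $\Theta k_0$ releases the surface gradually and is absent for $t\ge0$. The last equation of \eqref{approx} determines $c$. It says that the liquid moves with the contact point at the scale $e^{-R}$. By \eqref{slow},
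\begin{equation}\label{Vbound}
|V|\ls\ep^2+|c|.
\end{equation}

\subsection{Local existence}

We measure the size of a solution by
\[
\M(t)=\sup_\tau\big(|\varphi|_1+|U|_1+\br{u,p}_1\big)+|a|+|c|^{1/2}.
\]

\begin{prop}\label{local}
Fix $R$, and let $X=X_{r^{\alpha/2}}$ and $\mathcal D=D_{r^{\alpha/2}}$. The stationary state extends beyond $t_0$ to a solution of \eqref{approx} with $h\in C^{1/2}_{loc}(\mathcal D)$ and $\dt h\in C_{loc}^{1/2}(X)$. It extends past a time $T$ provided that, for $t<T$, we have $\M\le\ep^{3/4}$ and $(h,c)$ is uniformly continuous in $\mathcal D\times\R$.
\end{prop}
\begin{proof}
Work near a state with $\M\le\ep^{3/4}$. Given $(t,h,a,c)$, Proposition \ref{weighted} and a Neumann series give $(u,p)$ with $\br{u,p}_1\le C_Rr^{\alpha/2}$, depending smoothly on these arguments. Differentiate in $c$ and use Proposition \ref{weighted} with $W=1$, together with Proposition \ref{principal}. Since $\p_cQ_\parallel=\chi(\frac12+O(c))$, we find
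\[
\p_cv(-R)=R\big((2\pi)^{-1}+O(\ep^{3/4})\big)+O(1)>0.
\]
So the last equation of \eqref{approx} defines $c$ locally as a $C^2$ function of $(t,h,a)$. The problem becomes $\dt(h,a)=\mathfrak F(t,h,a)$, where $\mathfrak F$ is a $C^2$ map from an open subset of $\R\times\mathcal D\times\R$ to $X\times\R$.

Consider the derivative of $\mathfrak F$ in a direction $\eta\in\mathcal D$. Split the variations of $\varphi$ and $U$ into their values at the contact point and remainders of size $r^{\alpha/2}$. Apart from $A\eta$, the remainders occur only with coefficients of size $O(\ep^{3/4})$. The values at the contact point, and the variation of $c$, multiply functions of size $C_Rr^{\alpha/2}$. By Proposition \ref{weighted} with $j=0$, these numbers are bounded by $C_R\sup r^{-\alpha/4}[\p_s\eta]_0$, which is at most $\iota\|\eta\|_{\mathcal D}+C_{R,\iota}\|\eta\|_X$ for any $\iota>0$. Hence the derivative differs from $(A\eta,0)$ by a perturbation of small relative bound, and it is sectorial.

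The conclusion now follows from the local theory of fully nonlinear parabolic equations \cite[Theorem 8.1.1 and Proposition 8.2.1]{Lun}. For a $C^2$ map with sectorial derivative, that theory gives a local solution from any state at which $\mathfrak F$ lies in the closure of the domain. The solution is locally H\"older continuous in the domain after the initial time, and it continues as long as it is uniformly continuous there and stays inside the set where these hypotheses hold. We apply it from a time before $t_0$, where $\mathfrak F=0$.
\end{proof}

\section{A priori estimates}\label{sec_apriori}

Define the nonlinearity $f$ by
\begin{equation}\label{f_def}
\dt h=A(h-\ep\Theta h_0)+f,\qquad f=\tilde u_\perp-\chi\psi U-Vb_\perp,\qquad\tilde u=u-\hat u[h-\ep\Theta h_0].
\end{equation}
The velocity $\tilde u$ solves \eqref{stokes} with the data
\begin{equation}\label{tilde_data}
F,\qquad G,\qquad(S-\varphi)\bn-\chi N\bt,\qquad k-k^{lin}(h)+\ep\Theta(\mathcal Lh_0)\bn.
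\end{equation}
Each term here is at least quadratic in $(h,\varphi,u,p,\ep)$ or carries a factor $a$ or $c$.

Until Theorem \ref{closing} we assume that, for some $T\le t_1$ and all $t\le T$,
\begin{equation}\label{boot}
c\ge0,\qquad\M\le\ep^{3/4},\qquad|\delta_\theta f|_1\le\ep^{3/2}W_\theta\quad(0<\theta\le1).
\end{equation}
Lemma \ref{holder}, applied to $h-\ep\hat h$ and to $\hat h-h_0$, then gives
\begin{equation}\label{parabolic}
|\dt h|_1\ls\ep r^\alpha,\qquad[\delta_\theta\varphi]_1\ls\ep W_\theta,\qquad|\varphi-\ep\p_s\hat h|_1\ls\ep^{3/2}r^{-\alpha/8}.
\end{equation}
The last bound uses $\theta=1$. By \eqref{Vbound} we have $|V|+|a|\ls\ep^{3/2}$, and so $\|\varphi\|_*+\|Q\|_*+\|k\|_*\ls\ep$.

\subsection{Reduction to the slow system}

In this subsection and the next, time is fixed and primes denote derivatives in $\tau$. Put
\[
Y=|y|+|v|+\sqrt c,\qquad B=|yv|+|y^2-c|,\qquad\G=[\varphi]_1+[S]_1+[U]_1+\br{u,p}_1.
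\]
Let $\tilde\chi$ be the indicator function of $\{|\tau|\le R+\ep^{-1/2}+2\}$.

\begin{prop}\label{reduction}
We have
\begin{equation}\label{Gbound}
\G\ls(\tilde\chi B)^*+\ep r^\alpha\ls B+\ep r^\alpha,\qquad Y^*\ls Y+\ep r^\alpha.
\end{equation}
For $-R\le\tau\le0$ we have
\begin{equation}\label{ode}
\Big|y'-\frac{yv}\pi\Big|+\Big|v'-\frac{y^2-c}{2\pi}\Big|\ls\big(Y+e^{-(\tau+R+\ep^{-1/2})/4}\big)B+\ep r^\alpha.
\end{equation}
\end{prop}
\begin{proof}
Split $(u,p)$ into the solutions with data $(0,0,Q,k)$ and $(F,G,0,0)$. Apply Proposition \ref{principal} to the first and Proposition \ref{weighted} to the second, and substitute for $u_\perp$ from \eqref{approx}. This gives
\begin{equation}\label{identities}
\p_\tau S=m(D)(\dt h+\chi\psi U)+E_1,\qquad\p_\tau U=m(D)(\chi N)+E_2.
\end{equation}
Here $|E_i|_0\ls W+\ep r^{1/4}$ for every weight $W$ of rate $1/4$ that dominates $\|F\|_1+\|G\|_1$. By \eqref{extension},
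\begin{equation}\label{FG}
\|F\|_1+\|G\|_1\ls\big(|\varphi|_1^*+\ep r^\alpha\big)\br{u,p}_1\ls\ep^{3/4}\G.
\end{equation}

Since $|S|_1\ls|y|+\G$ and $|U|_1\ls|v|+\G$, we also have
\[
|\chi\psi U|_1+|\chi N|_1\ls\tilde\chi B+\ep^{3/4}\G.
\]
The first identity in \eqref{identities}, with \eqref{parabolic}, bounds $[S]_1$ by a constant times $(\tilde\chi B)^*+\ep^{3/4}\G^*+\ep r^\alpha$. The same bound follows for $[\varphi]_1$ from \eqref{vars}, because $|h|_1\ls\ep r^{3/4}$. It then follows for $\br{u,p}_1+[U]_1$ from Proposition \ref{weighted}. Taking envelopes and absorbing $\ep^{3/4}\G^*$ proves the first inequality of \eqref{Gbound}.

Next, $|y'|+|v'|\ls\G$. Hence $|B'|\ls\ep^{3/4}B^*+\ep r^\alpha$ and $|Y'|\ls\ep^{3/4}Y^*+\ep r^\alpha$. By \eqref{envelope}, $B^*\ls B+\ep r^\alpha$ and $Y^*\ls Y+\ep r^\alpha$, which completes the proof of \eqref{Gbound}. The first inequality in \eqref{FG} now improves the bound on the errors to $|E_i|_0\ls YB+\ep r^\alpha$.

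Finally, convolve \eqref{identities} with $\varrho$. The operator $\varrho*m(D)$ has a kernel of size $O(e^{-|\tau|/2})$ and integral $1/\pi$. We have $\psi=S+O(S^3)$ and $N=(S^2-c)(\frac12+O(S^2+c))$. Summing oscillations between $\tau$ and $\tau'$ by means of \eqref{Gbound}, we obtain
\[
|(\psi U)(\tau')-(yv)(\tau)|+\big|N(\tau')-\tfrac12(y(\tau)^2-c)\big|\ls e^{|\tau-\tau'|/4}(YB+\ep r^\alpha)(\tau).
\]
This gives \eqref{ode}. The exponential term there accounts for the region where $\chi\ne1$.
\end{proof}

\subsection{Bounds for the slow variables}

Define $\tau_1<0$ by $e^{\alpha\tau_1}=\ep^2$.

\begin{prop}\label{size}
We have $\M\ls\ep$ and
\begin{equation}\label{matching}
y(\tau_1)=\ep\hat y+O(\ep^{5/4}),\qquad v(\tau_1)=\ep\hat v+O(\ep^{5/4}).
\end{equation}
On $[-R,\tau_1]$ we have
\begin{equation}\label{cone}
|v|\le\tfrac9{10}y,\qquad\sqrt c\ls y,\qquad(\ep^{-1}+|\tau|)^{-1}\ls y\ls\ep.
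\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1 -- Matching.} At $\tau_1$ we have $r^{-\alpha/8}=\ep^{-1/4}$, so the formula for $y(\tau_1)$ follows from \eqref{parabolic} and the bound for $\hat h$ in $D_{r^\alpha}$. The data \eqref{tilde_data} are $O(\ep^{3/2})$ with the weight $W=1$, so $|\tilde u_\parallel|_1(\tau_1)\ls\ep^{3/2}|\tau_1|$. The formula for $v(\tau_1)$ then follows from \eqref{A_principal} and \eqref{parabolic}.

In particular $Y(\tau_1)\gtrsim\ep$. For $\tau\le\tau_1$ we have $|Y'|\ls Y^2+\ep^3e^{-\alpha|\tau-\tau_1|}$. A continuity argument for $1/Y$ gives
\[
Y\gtrsim(\ep^{-1}+|\tau|)^{-1},\qquad\ep r^\alpha\ls\ep Y^2.
\]
So on $[-R,\tau_1]$ the right side of \eqref{ode} is $O(\ep^{3/4}Y^2)$.

\emph{Step 2 -- The bound for $v$.} At a zero of either function $v\mp\frac9{10}|y|$, its one-sided derivatives are at most
\[
\frac1\pi\Big(\frac{y^2-c}2-\frac{81}{100}y^2\Big)+C\ep^{3/4}Y^2<0.
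\]
Both functions can therefore cross zero only downward. The first is nonpositive at $-R$, since $v(-R)=0$. The second is positive at $\tau_1$, by \eqref{matching}. Hence $|v|\le\frac9{10}|y|$ on $[-R,\tau_1]$.

\emph{Step 3 -- The bound for $c$.} Suppose that $|y|\le\iota\sqrt c$ at some point. Then $\sqrt c\gtrsim Y\gtrsim1/R$ there. For small $\iota$, the point thus lies in a subinterval of $[-R,\tau_1]$ of length $100\iota/\sqrt c$. By Step 2, $|y'|\ls y^2+\ep^{3/4}c$, so $|y|\le2\iota\sqrt c$ on this subinterval. Then $v'\le-c/(4\pi)$ there, and $v$ changes by more than $4\iota\sqrt c$. This contradicts Step 2.

It follows that $\sqrt c\ls|y|$, and so $Y\ls|y|$. In particular $y$ never vanishes, and it is positive by \eqref{matching}. Evaluating at $\tau_1$ gives $c\ls\ep^2$.

\emph{Step 4 -- The upper bound.} Suppose that the maximum $y_m$ of $y$ on $[-R,\tau_1]$, attained at $\tau_m$, satisfies $y_m>2y(\tau_1)$ and $y_m^2\ge8c$. Either $\tau_m=-R$ or $y'(\tau_m)=0$. In both cases $|v(\tau_m)|\ls\ep^{3/4}y_m$. To the right of $\tau_m$, as long as $y\ge y_m/2$, we have $v'\ge y_m^2/100$, and hence
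\[
y'\ge C^{-1}y_m^3(\tau-\tau_m)-C\ep^{3/4}y_m^2.
\]
So $y\ge(1-C\ep^{3/2})y_m$ all the way to $\tau_1$, a contradiction. This proves \eqref{cone}.

By \eqref{Gbound} and \eqref{boot}, $\G\ls\ep^{3/2}\tilde\chi^*+\ep r^\alpha$. The integrals of this function over $[\tau_1,0]$ and over $(-\infty,-R]$ are $O(\ep)$. Hence $Y\ls\ep$ everywhere, and $\M\ls\ep$.
\end{proof}

\subsection{Estimates for time differences}

The next estimate is the core of the proof.

\begin{prop}\label{differences}
For $0<\theta\le1$ we have
\begin{equation}\label{dc}
|\delta_\theta c|\,\max\big\{\ep^{-1},\min\{|\log\theta|,R\}\big\}\ls\ep\theta^\alpha,\qquad|\delta_\theta f|_1\ls\ep^2W_\theta.
\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1 -- Crude bounds.} For $r\ge\theta$, the first bound in \eqref{parabolic} gives $|\delta\varphi|_0\ls\ep\theta r^{\alpha-1}\le\ep Z_\theta$. For $r<\theta$ we sum the second bound from the scale $\theta$ inward. Altogether,
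\begin{equation}\label{dphi}
|\delta\varphi|_0\ls\ep Z_\theta,\qquad|\delta\varphi|_1\ls\ep W_\theta.
\end{equation}
Also $|\delta\Theta|\ls\theta$, $|\delta a|\ls\ep^2\theta$, and $|\delta V|\ls|\delta c|+\ep^2\theta$.

Apply Proposition \ref{weighted} to the difference of the two Stokes problems. For $j=0$ we use \eqref{extension} and the local product rules $H^1\cdot H^1\subset L^2$ in $\Omega$ and $H^{3/2}\cdot H^{1/2}\subset H^{1/2}$ on $\Sigma$. The terms of the data that contain $(\delta u,\delta p)$ have coefficients $O(\ep)$ and can be absorbed. We obtain
\begin{equation}\label{du}
\br{\delta u,\delta p}_0+[\delta U]_0\ls\ep Z_\theta+|\delta c|,\qquad\br{\delta u,\delta p}_1+[\delta U]_1\ls\ep W_\theta+|\delta c|.
\end{equation}
The errors in \eqref{identities} depend linearly on the data and on $V$. Hence
\begin{equation}\label{dE}
|\delta E_i|_{-1}\ls W+r^{1/4}\big(\ep Z_\theta(0)+|\delta c|\big)
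\end{equation}
for every weight $W$ of rate $1/4$ that dominates $\|\delta F\|_0+\|\delta G\|_0$.

\emph{Step 2 -- Scales larger than $\theta$.} By Step 1 we may take $W=C\ep(\ep Z_\theta+|\delta c|)$ in \eqref{dE}. On $[-R,0]$ the second identity in \eqref{identities} then gives
\[
\delta v'=-\frac{\delta c}{2\pi}+O\big((\ep+r^{1/4})|\delta c|+\ep Z_\theta\big).
\]
Integrating from $\tau=0$, where \eqref{du} controls $\delta v$, we find
\begin{equation}\label{outer}
\delta v=\frac{|\tau|}{2\pi}\delta c+O\big((1+\ep|\tau|)|\delta c|+\ep Z_\theta\big),\qquad\delta y=O(\ep Z_\theta).
\end{equation}
If $\log\theta\le-R$, then $\delta v(-R)=0$ yields $R|\delta c|\ls\ep\theta^\alpha$, which is the first bound in \eqref{dc}. In Steps 3 and 4 we therefore assume that $\log\theta>-R$.

\emph{Step 3 -- The slow system for differences.} Let $\bar y,\bar v,\bar Y$ denote the means of the values at the times $t$ and $t-\theta$. Put
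\begin{gather*}
M=|\delta y|+|\delta v|,\qquad\mathcal B=\bar YM+|\delta c|+\ep r^\alpha,\\
\G_\delta=[\delta\varphi]_0+[\delta S]_0+[\delta U]_0+\br{\delta u,\delta p}_0.
\end{gather*}
We repeat the proof of Proposition \ref{reduction} for the differences, now with $j=0$. By \eqref{parabolic}, $|\delta\dt h|_0\ls\ep r^\alpha$. At both times $|S|_1+|U|_1\ls\bar Y+\ep r^\alpha$, and $M\ls\ep$. Therefore
\[
|\delta(\chi\psi U)|_0+|\delta(\chi N)|_0\ls\mathcal B+\ep\G_\delta.
\]
To estimate $\delta\nabla\Phi$ we use \eqref{extension} with the weight $C(\mathcal B+\ep\G_\delta)^*/(\bar Y^*+\ep r^\alpha)$, which has rate $4\alpha$, and also with the weight $C\ep$. Since $\br{u,p}_1\ls\ep\bar Y+\ep r^\alpha$ at both times, this gives
\[
\|\delta F\|_0+\|\delta G\|_0\ls\ep(\mathcal B+\G_\delta)^*+\ep r^\alpha.
\]
As before, \eqref{identities}, \eqref{dE}, and Proposition \ref{weighted} now yield $\G_\delta\ls\mathcal B^*$. Consequently
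\[
|(\bar YM)'|\ls(\ep\bar Y+\ep r^\alpha)M+\ep\G_\delta\ls\ep\mathcal B^*,
\]
and \eqref{envelope} gives $\mathcal B^*\ls\mathcal B$.

On a unit interval, $\delta(\psi U)$ and $\delta N$ differ by $O(\ep\mathcal B)$ from the values of $\bar y\,\delta v+\bar v\,\delta y$ and $\bar y\,\delta y-\delta c/2$ at its center. Convolving with $\varrho$ as before, we obtain on $[-R,0]$
\begin{equation}\label{dode}
\begin{gathered}
\pi\,\delta y'=\bar y\,\delta v+\bar v\,\delta y+O(\mathcal E),\qquad\pi\,\delta v'=\bar y\,\delta y-\tfrac12\delta c+O(\mathcal E),\\
\mathcal E=\ep\bar YM+(\ep+r^{1/4})|\delta c|+\ep r^\alpha.
\end{gathered}
\end{equation}

\emph{Step 4 -- Comparison.} Changing the sign of all differences if necessary, assume that $\delta c\ge0$. Let $\tau_*=\min\{\log\theta,-\iota/\ep\}$, which lies in $(-R,\tau_1)$. We claim that
\begin{equation}\label{start}
|\delta y(\tau_*)|+\Big|\delta v(\tau_*)-\frac{|\tau_*|}{2\pi}\delta c\Big|\ls\iota|\tau_*|\delta c+\ep\theta^\alpha.
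\end{equation}
If $\tau_*=\log\theta$, this is \eqref{outer}. Otherwise, start from \eqref{outer} at $\log\theta$ and integrate \eqref{dode} down to $\tau_*$. The coefficients are $O(\ep)$ and the interval has length at most $\iota/\ep$. Gronwall's inequality gives $M\ls|\tau_*|\delta c+\ep\theta^\alpha$ on this interval, and a second integration gives \eqref{start}.

Put
\[
\lambda_1=\delta v-2\delta y,\qquad\lambda_2=2\delta v+\delta y,
\]
and fix $\iota$ so small that $\lambda_i(\tau_*)\ge\frac1{10}|\tau_*|\delta c-C\ep\theta^\alpha$ for $i=1,2$. On $[-R,\tau_*]$ the bounds \eqref{cone} give $\bar Y\ls\bar y\ls\ep$ and $3\bar y+2\bar v\ge\bar y$, and we have $r^{1/4}\le\ep$. By \eqref{dode},
\[
-\pi\lambda_i'=\frac i2\,\delta c+\frac{3\bar y+2\bar v}5\,\lambda_{3-i}+O(\bar y|\lambda_i|+\mathcal E),\qquad i=1,2.
\]
Wherever $\lambda_1,\lambda_2\ge0$, the first two terms on the right absorb the parts of $\mathcal E$ that involve $\delta c$ and $\lambda_{3-i}$. There we get
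\[
\lambda_i'\le C\ep\lambda_i+C\ep e^{\alpha\tau}.
\]

Let $\lambda_0=C_1\ep e^{\alpha\tau}$ with $C_1$ large. At a point where $\lambda_i=\lambda_0\le\lambda_{3-i}$ we then have $(\lambda_i-\lambda_0)'<0$. So the inequality $\min\{\lambda_1,\lambda_2\}>\lambda_0$ is preserved as $\tau$ decreases. If $|\tau_*|\delta c$ exceeded a large multiple of $\ep\theta^\alpha$, this inequality would hold at $\tau_*$, and hence at $-R$. That is impossible, because $\lambda_1+2\lambda_2=5\delta v$ vanishes at $-R$. Thus $|\tau_*|\delta c\ls\ep\theta^\alpha$, which proves the first bound in \eqref{dc}.

\emph{Step 5 -- Synthesis.} Summing \eqref{du} gives $|\delta U|_1\ls\ep W_\theta+(1+|\tau|)|\delta c|$. Near the support of $\chi$ we have $|\tau|\le2R$, so the bound just proved gives
\[
(1+|\tau|)|\delta c|\ls\ep\theta^\alpha\big(1+\log_+(\theta/r)\big)\ls\ep W_\theta.
\]
With \eqref{dphi} and $\M\ls\ep$, this shows that $|\delta(\chi\psi U)|_1\ls\ep^2W_\theta$. We also know that $|\delta c|+|\delta a|+|\delta V|\ls\ep^2\theta^\alpha$. By \eqref{dphi} and \eqref{du}, the differences of the data \eqref{tilde_data} then satisfy the hypothesis of Proposition \ref{weighted} with $j=1$ and $W=C\ep^2W_\theta$. So $|\delta\tilde u_\perp|_1\ls\ep^2W_\theta$, and \eqref{f_def} gives the second bound in \eqref{dc}.
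\end{proof}

\subsection{Closing the estimates}

\begin{thm}\label{closing}
For small $\ep$ and every $R\ge\ep^{-2}$ there is $T_R\in(t_0,t_1)$ such that \eqref{approx} has a solution on $(-\infty,T_R]$ that satisfies \eqref{boot} and $c(T_R)=0$.
\end{thm}
\begin{proof}
The inequalities \eqref{boot} are strict for $t\le t_0$. For the solution of Proposition \ref{local}, $f$ is locally $C^{1/2}$ in time with values in $X$, so the best constants in \eqref{boot} depend continuously on $T$. Propositions \ref{size} and \ref{differences} improve $\ep^{3/4}$ and $\ep^{3/2}$ to $C\ep$ and $C\ep^2$.

While \eqref{boot} holds, \eqref{Gbound} gives $[\varphi]_1\le C_Rr^\alpha$ and \eqref{parabolic} gives $[\delta_\theta\varphi]_1\ls\theta^\alpha r^{-\alpha/8}$. Interpolating, $[\delta_\theta\varphi]_1\le C_R\theta^{\alpha/4}r^{\alpha/2}$. Together with \eqref{dc}, this verifies the continuation criterion of Proposition \ref{local}.

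The solution therefore exists and obeys \eqref{boot} until either $c$ vanishes or $t=t_1$. At $t_1$, \eqref{matching} and Proposition \ref{data} would give $v(\tau_1)/y(\tau_1)=1+O(\ep^{1/4})$, contrary to \eqref{cone}. So $c$ vanishes first.
\end{proof}

\section{Proof of the main result}\label{sec_proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1 -- Passage to the limit.} Fix $\ep$ and let $R\to\infty$. The solutions of Theorem \ref{closing} have $\M\ls\ep$. By \eqref{dc}, \eqref{dphi}, and \eqref{du}, they are equicontinuous in time in the local norms. Along a subsequence, $T_R\to T_\infty$ and the solutions converge, strongly in any weaker local norm.

In the limit $c(T_\infty)=0$ and $c(t_0)>0$. Let $T$ be the first zero of $c$. Away from the contact points, the limit satisfies the first four lines of \eqref{approx} with $\chi=1$. It inherits \eqref{parabolic}, \eqref{matching}, the bound $|\delta_\theta c|\ls\ep^2\theta^\alpha$, and \eqref{cone} on all of $(-\infty,\tau_1]$. On this half-line we also have
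\begin{equation}\label{limit_ode}
\G\ls B+\ep r^\alpha,\qquad\Big|y'-\frac{yv}\pi\Big|+\Big|v'-\frac{y^2-c}{2\pi}\Big|\ls yB+\ep r^\alpha.
\end{equation}

\emph{Step 2 -- The terminal profile.} At time $T$ we have $c=0$. Let $q=v/y$, and define a new variable by $d\varsigma=y\,d\tau/\pi$. By \eqref{cone}, $\varsigma\to-\infty$ as $\tau\to-\infty$. By \eqref{limit_ode},
\[
\frac{dq}{d\varsigma}=\frac12-q^2+O(\mathfrak e),\qquad\frac{d\log y}{d\varsigma}=q+O(\mathfrak e),\qquad\mathfrak e=y+\frac{\ep r^\alpha}{y^2}\ls\ep.
\]
Suppose that $q>2^{-1/2}+C\ep$ at some point, with $C$ large. Then $q$ increases past $\frac9{10}$ as $\varsigma$ decreases, contrary to \eqref{cone}. Suppose instead that $q<2^{-1/2}-C\ep$ at some point. Then, as $\varsigma$ decreases, $q$ falls below $-\frac12$ and stays there. This forces $y\to\infty$, again contrary to \eqref{cone}.

Hence $q=2^{-1/2}+O(\ep)$ on $(-\infty,\tau_1]$. For $t\le0$, \eqref{matching} and Proposition \ref{data} give $v(\tau_1)/y(\tau_1)\le\frac14+O(\ep^{1/4})$. It follows that $T>0$.

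It also follows that $y\to0$ as $\tau\to-\infty$, and so $\mathfrak e\to0$. The same argument on the half-lines $(-\infty,\tau]$ now shows that $q\to2^{-1/2}$. Since $(1/y)'=-(q+o(1))/\pi$, we conclude that
\[
y=\frac{\sqrt2\,\pi+o(1)}{|\tau|},\qquad v=\frac{\pi+o(1)}{|\tau|},\qquad\G=O(\tau^{-2}).
\]
The quantity $\G$ controls the oscillation of $S$, and of $u$ on $\Omega_\tau$. Moreover $u$ is vertical on the wall, and $V(T)=V_{max}$. This gives the third item.

\emph{Step 3 -- The contact law for $t<T$.} Now $c>0$. Let $d=|v|+|y-\sqrt c|$, so that $B\ls yd$ for $\tau\le\tau_1$. By \eqref{limit_ode},
\[
\pi\big(v(y-\sqrt c)\big)'=yv^2+\tfrac12(y+\sqrt c)(y-\sqrt c)^2+O(y^2d^2+r^\alpha)\ge\tfrac18yd^2-Cr^\alpha.
\]
Since $y\gtrsim\sqrt c$ and $v(y-\sqrt c)$ is bounded, the integral $I(\tau)=\int_{-\infty}^\tau d^2$ is finite. As $d$ is Lipschitz, $d\to0$ as $\tau\to-\infty$. Integrating the inequality then gives
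\[
\sqrt c\,I\ls I'+e^{\alpha\tau}.
\]
So $I$ decays exponentially as $\tau\to-\infty$, and hence so does $d$. Thus, for each $T'<T$, there is $\lambda>0$ such that
\[
|S-\sqrt c|_1+|U|_1+\G\le C_{T'}r^\lambda\qquad\text{for }t\le T',\ \tau\le0.
\]

It follows that the tangent of the free surface and the velocity are H\"older continuous up to the contact points. There $u=Ve_2$ and $\cos\omega=-\sqrt{1-c}$. For $t\ge0$ we have $\Theta=0$, so the equation for $\dot a$ is the contact law in \eqref{model}. The remaining equations of \eqref{model} are \eqref{stokes}, \eqref{traction}, and \eqref{kinematic}.

\emph{Step 4 -- Regularity and conclusion.} The angle between $\p_sz$ and the upward vertical is $\int_0^s\kappa+\arcsin S$. For $\tau\le\tau_1$ we have $S=(1+O(\ep))y>0$. For $\tau_1\le\tau\le0$ we have $S=\ep\p_s\hat h+O(\ep^{5/4})$, which is positive when $s$ is below a fixed constant, because $\hat y\ge1$. For larger $s$ the term $\int_0^s\kappa$ dominates.

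By symmetry, the angle therefore lies in $(0,\pi)$ on $(0,s_0)$ for all $t\le T$, and it stays away from $0$ and $\pi$ for $t\le T'<T$. Hence $\Sigma(t)$ is the graph of a function $\zeta$ on $[-\ell,\ell]$, whose slope is bounded for $t\le T'$.

The bound $\G\le C_{T'}r^\lambda$ gives the Sobolev regularity of Definition \ref{regular} for every exponent between $1$ and $2/(2-\lambda)$. The functions $\p_1\zeta$ and $u$ are continuous in time and locally uniformly H\"older in space, so the kinematic condition shows that $\zeta$ is $C^1$. We thus have a regular solution on $[0,T)$.

The first item follows from $\M\ls\ep$ and \eqref{dphi}. The second follows from
\[
0<\sin^2\omega(t)=c(t)-c(T)\ls\ep^2(T-t)^\alpha
\]
and Theorem \ref{main_unique}.
\end{proof}

\appendix

\section{Uniqueness}\label{app_unique}

The proof applies the energy estimate and the $H^{3/2}$ surface estimate of \cite{GT1} to the difference of two solutions.

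\begin{proof}[Proof of Theorem \ref{main_unique}]
Let $(u^i,P^i,\zeta^i)$, $i=1,2$, be the two solutions and put $\eta=\zeta^2-\zeta^1$. By conservation of mass, $\eta$ has mean zero. It suffices to treat a short time interval, on which $\eta$ is uniformly small. Primes now denote $\p_1$, and constants may depend on the solutions.

Take a smooth function $\phi(x_2)$ that vanishes for $x_2\le0$ and equals $1$ near both surfaces. Then $\Psi(x)=x+\eta(x_1)\phi(x_2)e_2$ maps $\Omega^1(t)$ onto $\Omega^2(t)$. Put
\[
\mathsf u=u^2\circ\Psi-u^1,\qquad\mathsf p=P^2\circ\Psi-P^1,\qquad\mathcal N=(-\p_1\zeta^1,1).
\]
We have $\mathcal H(\zeta^2)-\mathcal H(\zeta^1)=(\mathsf b\eta')'$, where
\[
\mathsf b=\int_0^1\big(1+(\p_1\zeta^1+\lambda\eta')^2\big)^{-3/2}d\lambda.
\]
With $q>1$ as in Definition \ref{regular}, $\mathsf b$ and $1/\mathsf b$ are bounded in $W^{1,q}$. The traces of $u^i$ are bounded in $W^{1,q}$ as well, so the kinematic condition bounds $\dt\mathsf b$ in $L^q$. In addition, $\nabla u^i$ and $P^i$ are bounded in a Lebesgue space of exponent greater than $2$.

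Let $\mathsf e=\|\eta\|_{W^{1,n}}$, with $n<\infty$ large. Subtracting the two weak formulations and using H\"older's inequality gives $\|\diverge\mathsf u\|_{L^2}\ls\mathsf e$ and
\begin{equation}\label{diff_weak}
\int_{\Omega^1}(e(\mathsf u)-\mathsf pI):\nabla w+\beta\int_{\Sigma_s^1}\mathsf u\cdot w=\int_{-\ell}^\ell\big((\mathsf b\eta')'-g\eta\big)w\cdot\mathcal N+O(\mathsf e\|w\|_{H^1})
\end{equation}
for all $w\in H^1$ tangent to the wall.

Test functions in $H^1_0$ control $\mathsf p$ up to a constant, and one fixed test function with nonzero flux controls the constant. Vertical extensions of functions in $H^{1/2}_{00}(-\ell,\ell)$ then control $(\mathsf b\eta')'$ in the dual of that space, and hence $\mathsf b\eta'$ in $H^{1/2}$. Since $1/\mathsf b$ is a multiplier on $H^{1/2}$, we obtain
\[
\|\mathsf p\|_{L^2}+\|\eta\|_{H^{3/2}}\ls\|\mathsf u\|_{H^1}+\mathsf e.
\]
The embedding $H^{3/2}\subset W^{1,n}$ is compact. So for every $\iota>0$,
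\begin{equation}\label{interp}
\mathsf e\le\iota\|\mathsf u\|_{H^1}+C_\iota\|\eta'\|_{L^2}.
\end{equation}

Now take $w=\mathsf u$ in \eqref{diff_weak}. We have $\mathsf u\cdot\mathcal N=\dt\eta+\mathsf v\eta'$, where $\mathsf v$ is the horizontal component of $u^2$ on its free surface. Since $\mathsf v(\pm\ell)=0$,
\[
\int(\mathsf b\eta')'\,\mathsf u\cdot\mathcal N=\big[\mathsf b\eta'\dt\eta\big]_{-\ell}^\ell-\frac12\frac d{dt}\int\mathsf b|\eta'|^2+\frac12\int\dt\mathsf b\,|\eta'|^2-\frac12\int\Big(\frac{\mathsf v}{\mathsf b}\Big)'|\mathsf b\eta'|^2.
\]
The boundary term is nonpositive because $\sv$ is increasing, and the last two integrals are $O(\mathsf e^2)$. Korn's inequality and the bound for $\mathsf p$ give
\[
\frac d{dt}\int\mathsf b|\eta'|^2+C^{-1}\|\mathsf u\|_{H^1}^2\ls\mathsf e^2.
\]
By \eqref{interp} and Gronwall's inequality, $\eta=0$. Then $\mathsf u=0$ and $\mathsf p=0$.
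\end{proof}

\end{document}
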